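\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
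\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Lc}{\mathfrak{c}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lp}{\mathfrak{p}}
\newcommand{\Lt}{\mathfrak{t}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\nor}{\operatorname{nor}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\gl}{\mathrm{gl}}

\begin{document}

\title{$P=W$ for affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $G$ be a complex almost simple simply connected group and $\gamma\in(\Lie G)((t))$ any integral elliptic element. We prove that the perverse filtration on the centralizer-invariant cohomology of the Iwahori affine Springer fiber over $\gamma$ is the weight filtration of an explicit affine variety attached to the braid of $\gamma$. Consequently the filtration is canonical and multiplicative, and the orbits of components are counted by the pure cohomology of a Lusztig variety.
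\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a classical Springer fiber, the centralizer-invariant part of the top cohomology is an irreducible representation of the Weyl group $W$. Affine Springer fibers behave differently: Tsai \cite{Ts} showed that in depth $>1$ the centralizer has $|W|$ orbits of components. Yun \cite{Yu26} traced this to the perverse filtration, whose Lefschetz symmetry copies classes of lower degree into the top degree. That filtration is defined by placing the affine Springer fiber in a Hitchin fibration. One would like to know what it is in local terms.

Throughout, $G$ is an almost simple simply connected group over $\C$ with Lie algebra $\Lg$, maximal torus $T$ and adjoint quotient $\chi:\Lg\to\Lc$. Let $x\in X_*(T)\otimes\Q$ lie in an alcove, let $I$ be its Iwahori subgroup, and put $\sigma=\exp(2\pi ix)\in T$. Let $\gamma\in\Lg((t))$ be regular semisimple and integral, with anisotropic centralizer $Z(\gamma)$. Then
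\[\CX_\gamma=\{g\in G((t))/I\mid\Ad(g^{-1})\gamma\in\Lie I\}\]
is projective of pure dimension $d=\frac12(N-\rank G)$, where $N$ is the valuation of the discriminant of $\gamma$ \cite{KL88,Be96}. Put $H_\gamma=H^*(\CX_\gamma,\Q)^{Z(\gamma)}$, so that $\dim H^{2d}_\gamma$ is the number of orbits of components. A $t$-adically small change of $\gamma$ in its Cartan subalgebra does not change $\CX_\gamma$. We may thus assume that $a_0=\chi(\gamma)$ is the germ of a point of a Hitchin base. This gives the perverse filtration $P_\bullet H_\gamma$; see Section \ref{secgeom}.

On a small circle $a_0$ traces a positive braid $\beta=(i_1,\dots,i_N)$, defined in Section \ref{secbraid}. Let $w\in W$ be its image. With $\mathbf u_i$ the simple root subgroups and $\dot s_i$ the Tits representatives, put
\[\CB_\beta=\{c\in\C^N\mid \mathbf u_{i_1}(c_1)\dot s_{i_1}\cdots\mathbf u_{i_N}(c_N)\dot s_{i_N}\text{ is conjugate to }\sigma\}.\]
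The finite group $A=T^w$ acts on $\CB_\beta$ by conjugation, and $Z(\gamma)$ is the product of $A$ and a pro-unipotent group. Write $\mathsf W_\bullet$ for Deligne's weight filtration. We prove

\begin{theorem}\label{main} There is a homotopy equivalence $\CX_\gamma/A\to\CB_\beta/A$ such that, under the induced ring isomorphism $H_\gamma\cong H^*(\CB_\beta,\Q)^A$,
\[P_k=\mathsf W_{2k}=\mathsf W_{2k+1}\quad\text{for all }k.\]
\end{theorem}

Let $Y_\beta$ be the variety of sequences of Borel subgroups $(B_0,\dots,B_N)$ with $B_N=\sigma B_0\sigma^{-1}$ and with $B_{k-1},B_k$ in relative position $s_{i_k}$. Allowing also $B_{k-1}=B_k$ gives its compactification $\bar Y_\beta$.

\begin{corollary}\label{cor}
(i) The filtration $P_\bullet H_\gamma$ is independent of the global data. It is multiplicative, and $H_\gamma\otimes\C\cong\operatorname{Gr}^PH_\gamma\otimes\C$ as rings.

(ii) If $T_\beta$ is the image of $\beta$ in the Hecke algebra $\mathbf H_q$ of $W$, then
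\[\sum_{j,k}(-1)^jq^k\dim\operatorname{Gr}^P_kH^j_\gamma=(q-1)^{-\rank G}\operatorname{Tr}(T_\beta\mid\mathbf H_q).\]

(iii) The number of $Z(\gamma)$-orbits of components of $\CX_\gamma$ is the dimension of the image of $H_T^*(\bar Y_\beta,\Q)\to H_T^*(Y_\beta,\Q)$.
\end{corollary}

A comparison of this kind was proposed by Trinh \cite{Tr21}, following the type $A$ predictions of \cite{ORS,STZ}. His varieties have unipotent monodromy and a flag where ours have the monodromy $\sigma$. The local perverse filtration goes back to \cite{MY14,MiS13} for plane curves and to \cite{OY16} for homogeneous $\gamma$, and for homogeneous $\gamma$ the relevant moduli spaces were constructed in \cite{BBMY}. Multiplicative splittings for compactified Jacobians are studied in \cite{MD26}, and the components in type $A$ are counted in \cite{KT}. Independence of the global data is asked for in \cite{Yu26}. The content of Theorem \ref{main} is the equality of filtrations, in all types and without homogeneity. We do not treat non-elliptic elements or the non-invariant part of the cohomology.

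The global $P=W$ conjecture \cite{dCHM} was proved for $GL_n$ by means of tautological generators \cite{MS24,HMMS}; see \cite{Su26} for reductive groups. We use no generators. Instead we move a Frobenius element acting on $H^*(\CB_\beta)$ to the other side, where it becomes an endomorphism of the direct image complex of the Hitchin map. This is possible because, for large Higgs fields, the Hitchin map depends asymptotically only on the valuations of the Stokes data, and Galois conjugation preserves valuations. The support theorem then reduces the computation of eigenvalues to $H^1$ of one abelian variety. The analysis rests on work of Donaldson \cite{Do92}, Simpson \cite{Si88,Si90} and Mochizuki \cite{Mo16}, and is guided by the harmonic maps to buildings of \cite{KNPS}.

Sections \ref{secbraid} and \ref{secnorm} describe the two sides on a disc. Section \ref{secgeom} collects facts on the Hitchin fibration. Section \ref{secFr} deduces Theorem \ref{main} from four statements about Stokes data, which are proved in Section \ref{secWKB}. Corollary \ref{cor} is proved in Section \ref{seccomp}. Appendix \ref{app} treats a boundary value problem.

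\section{A review on braids and Stokes data}\label{secbraid}

We follow the usual description of Stokes data; compare \cite{Bo14,BBMY}. Let $B=TU$ be the standard Borel subgroup and $K$ the standard compact form, so $\dot s_i\in K$. Put $T_c=T\cap K$, $\Lp=i\Lie K$, $\Lt=\Lie T$, $\La=\Lt\cap\Lp$, and let $\Lt^\perp$ be the sum of the root spaces. Realize $G$ as a matrix group with $K$ unitary and $T$ diagonal. Let $\Psi$ be the set of weights of $T$ on the matrix algebra, and write a matrix as $g=\sum_{\nu\in\Psi}g_\nu$.

Choose $m$, divisible by the order of the Tits group, so that $mx$ is a cocharacter and $\gamma$ splits over $\C((z))$, where $z^m=t$. Put $\zeta=e^{2\pi i/m}$ and $D_r=\{|z|\le r\}$. There is a holomorphic $\Lt$-valued germ $\lambda$ with $\chi(\lambda)=a_0$ and $\lambda(\zeta z)=w\lambda(z)$ for some $w\in W$. Ellipticity says that $1-w$ is invertible on $\Lt$, so $\lambda(0)=0$. Put $\phi=\re\int_0^z\lambda\,dz/z$, with values in $\La$. In polar coordinates
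\begin{equation}\label{polar}
\partial_\theta\phi=-\im\lambda,\qquad r\partial_r\phi=\re\lambda .
\end{equation}
After rescaling $t$, the following hold on $D_5\smallsetminus0$.
\begin{enumerate}
\item[(S1)] If $\nu\in\Psi$ and $\nu\lambda\not\equiv0$, then $\nu\lambda$ has no zero and $\partial_\theta\arg\nu\lambda>0$. So the critical points of $\nu\phi$ on a circle are strict maxima, where $\nu\lambda>0$, and strict minima, where $\nu\lambda<0$.
\item[(S2)] The points where $\alpha\lambda>0$ for some root $\alpha$ form disjoint curves $\Gamma_j$, each meeting every circle once and transversally. The set $\Phi_j$ of such roots is constant along $\Gamma_j$, and $\alpha\phi>0$ on $\Gamma_j$ for $\alpha\in\Phi_j$.
\end{enumerate}
Number the curves counterclockwise, so that $\Gamma_{j+n}=\zeta\Gamma_j$. Let $\Omega_j$ be the closed sector between $\Gamma_j$ and $\Gamma_{j+1}$, with $0$ removed. Inside $\Omega_j$ the vector $\partial_\theta\phi$ lies in one Weyl chamber, which we may assume dominant for $j=0$. Joining consecutive chambers by minimal galleries, for $0\le j\le n$, gives the word $\beta$. Put $\dot w=\dot s_{i_1}\cdots\dot s_{i_N}$.

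The set $\Phi_j$ consists of the roots that turn from positive to negative on $\partial_\theta\phi$ at $\Gamma_j$. It is therefore the set of roots of a unipotent group $U_j$. Define
\[\tilde\CB=\{(g_j)_{j\in\Z}\mid g_j\in G,\ \ v_j:=g_{j-1}^{-1}g_j\in U_j,\ \ g_{j+n}=\sigma g_j\dot w^{-1}\}.\]
The last condition amounts to $g_0^{-1}\sigma g_0=v_1\cdots v_n\dot w$. The roots $s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ enumerate $\Phi_1,\dots,\Phi_n$, and $Z_G(\sigma)=T$. Hence $\tilde\CB$ is a left $T$-torsor over $\CB_\beta$, with $A$ acting on the right.

Put $\CY=\CB_\beta/A$, and $\|b\|=\log\max(1,|c_1|,\dots,|c_N|)$ for $b\in\CY$. By semialgebraic triviality, large sublevel sets of $\|\cdot\|$ are compact deformation retracts of $\CY$. All these varieties are defined over a number field $k_0$. Fix a prime $\ell$ and a geometric Frobenius element $\Fr\in\operatorname{Gal}(\bar\Q/k_0)$ at a place of large residue characteristic and of norm $q$. By \cite{De74}, $\mathsf W_jH^*(\CY,\Ql)$ is the part on which the eigenvalues of $\Fr$ have absolute value $\le q^{j/2}$.

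\section{Higgs fields on a disc and normalizations}\label{secnorm}

Let $1\le r\le4$. Maps on $D_r$ are smooth up to the boundary and carry the $C^\infty$ topology. Let $\CE^r$ be the space of holomorphic $X:D_r\to\Lg$ with $X(\zeta z)=\Ad(\sigma)X(z)$ and $X(0)\in\La$. Conjugation by $z^{mx}$ identifies $\Lie I$ with the formal series having this equivariance. A \emph{gauge transformation} is a holomorphic $p:D_r\to G$ with $p(\zeta z)=\sigma p(z)\sigma^{-1}$ and $p(0)\in\exp\La$. These form a contractible group.

Put $\inv(X)=(\chi(X),X(0))$. It lies in the vector space $\mathbf A^r$ of pairs consisting of a $\zeta$-invariant holomorphic map $D_r\to\Lc$ and an \emph{exponent} $\tau\in\La$. We write $a$ for such a pair, $a_0$ for $(a_0,0)$, and $|a-a_0|$ for the sup norm, which we always assume small. On $\frac14\le|z|\le r$ the map $a$ has a unique lift $\lambda_a$ close to $\lambda$. As $\Lt^w=0$, the form $\lambda_a\,dz/z$ has a unique $w$-equivariant primitive. Let $\phi_a$ be its real part.

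An \emph{eigenframe} of $X$ on a circle is a loop $g$ in $G$ with $\Ad(g)\lambda_a=X$ and
\begin{equation}\label{equiv}
g(\zeta z)=\sigma g(z)\dot w^{-1}.
\end{equation}
Eigenframes form a torsor under the $w$-equivariant loops in $T$, a group which is the product of $A$ and a vector space. So there are $|A|$ homotopy classes of them. Each class contains a unique \emph{parallel} frame, meaning that $g^{-1}dg\in\Lt^\perp$. Let $\CN^r\subset\CE^r$ consist of the $X$ having a unitary eigenframe on $\partial D_r$, and put $\bar\CN^r=\CN^r/T_c$. Subscripts will denote preimages of subsets of the base. Let $\bS=G/K$, with base point $o$.

\begin{lemma}\label{normal}
(i) Gauge transformations give a $T_c$-equivariant deformation retraction $\nor$ of $\{X\in\CE^r\mid\inv(X)\text{ is near }a_0\}$ onto $\CN^r$.

(ii) The map $\inv$ on $\CN^r$ is proper.

(iii) There are homeomorphisms $\bar\CN^r_{a_0}\cong\CX_\gamma/A$. Under them, restriction followed by $\nor$ is homotopic to the identity.

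(iv) A neighborhood of $\CN^1_{a_0}$ in $\CE^1$ has a $T_c$-equivariant retraction $\rho$ onto it.
\end{lemma}

\begin{proof} (i) For $|z|=r$, move $o$ geodesically to the nearest point of the flat $g(z)\exp(\La)o$. Every loop in $\bS$ is uniquely $p\cdot o$ with $p$ holomorphic on $D_r$ and $p(0)\in\exp\Lp$ \cite[Ch.~8]{PS86}. By uniqueness our loops give gauge transformations, and we replace $X$ by $\Ad(p^{-1})X$.

(ii) The norm of $X\in\CN^r$ is bounded on $\partial D_r$ by its eigenvalues, hence on $D_r$. For $\xi\in\La$ the function $\Ad(g)\xi$ is then holomorphic and bounded on $\frac14\le|z|\le r$, and Hermitian on $\partial D_r$. It extends across $\partial D_r$ by reflection, and Montel's theorem applies.

(iii) Since $\dot w^m=1$, there is $g_0\in G((z))$ with $g_0(\zeta z)=\dot wg_0(z)$. By Steinberg's theorem we may assume $\gamma=\Ad(g_0^{-1})\lambda$. Then $h\mapsto z^{mx}h^{-1}g_0^{-1}$ and the Iwasawa decomposition identify $\CX_\gamma$ with $T_c\backslash\tilde\CX_\gamma$. Here $\tilde\CX_\gamma$ is the compact space of Laurent polynomial loops $g$ that are unitary on $\partial D_r$, satisfy (\ref{equiv}), and make $\Ad(g)\lambda$ regular at $0$. The map $g\mapsto\Ad(g)\lambda$ embeds $\tilde\CX_\gamma/A$ in $\CN^r_{a_0}$.

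Conversely, let $g$ be a unitary eigenframe of $X\in\CN^r_{a_0}$. The map $gT$ is meromorphic at $0$, so by reflection it is algebraic on $\C^\times$. It has an algebraic lift $g_1$. The loop $g_1^*g_1$ in $T$ is algebraic and positive on the circle, hence constant. So $g=g_2\exp\psi$ for a unique unitary Laurent polynomial loop $g_2$ and a unique $\Lt$-valued $\psi$ of mean zero. By uniqueness $g_2$ satisfies (\ref{equiv}). This proves surjectivity. The homeomorphisms vary continuously with $r$, which gives the homotopy.

(iv) By (iii), $\CN^1_{a_0}$ is a compact real algebraic subset of a finite-dimensional $T_c$-stable subspace. Project equivariantly to this subspace, and use the gradient flow of an invariant non-negative defining polynomial.
\end{proof}

For a map $u=k\cdot o$ to $\bS$, write $k^{-1}dk=\omega+\frac12(\varphi\,dz+\varphi^*d\bar z)$ with $\omega$ valued in $\Lie K$, and put $\nabla=d+\omega$. Then $u$ is harmonic if and only if Hitchin's equations hold:
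\begin{equation}\label{Hit}
\nabla_{\bar z}\varphi=0,\qquad[\nabla_z,\nabla_{\bar z}]=-\tfrac14[\varphi,\varphi^*].
\end{equation}
By the Mostow decomposition, $u$ has a unique lift $k_u$ to $\exp(\La)\exp(\Lp\cap\Lt^\perp)$. If $u,u'$ are harmonic, then $\dist(u,u')$ and $|du|^2$ are subharmonic, and
\begin{equation}\label{convex}
\Delta\dist(u,u')^2\ge2\,|du-\mathsf P\,du'|^2,
\end{equation}
where $\mathsf P$ is geodesic parallel transport; see \cite{SY79}. Taking $u'$ constant bounds $|du|$ in the interior by the diameter of the image.

Let $\CH^r$ be the space of harmonic $u:D_r\smallsetminus0\to\bS$ with $u(\zeta z)=\sigma u(z)$ such that $\dist(u,|z|^\tau o)$ is bounded for some exponent $\tau\in\La$. Convergence means convergence of $\tau$, and of $u$ on compact sets. The following is proved in Appendix \ref{app}.

\begin{proposition}\label{Dir}
(i) Each exponent and each equivariant boundary loop determine a unique $u\in\CH^r$, which depends continuously on them.

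(ii) There is a $T_c$-equivariant homeomorphism $\exp(\La)\backslash\CH^r\cong\CE^r$, $u\mapsto X$, with $X(0)=\tau$. In the lift $k_u$ one has $z\varphi=\Ad(e)X$, where $e:D_r\to G$ is continuous and equivariant, depends continuously on $u$, and has $e(0)\in\exp\La$. Restriction to a smaller disc commutes with this map up to a gauge transformation depending continuously on $u$.
\end{proposition}

\section{Geometric preparation}\label{secgeom}

Let $\mathsf C$ be a smooth projective curve of genus $\mathsf g$ with a point $0$ and a local coordinate $t$. Let $\CL$ be a line bundle of degree $>2\mathsf g+N+4$, trivialized near $0$. Let $\CA$ be the base of the $\CL$-twisted Hitchin fibration and $\CP$ its Picard stack \cite{Ng10}. A \emph{globalization} is a point $a_0\in\CA$ with the given germ that is transversal to the discriminant away from $0$. When $\deg\CL$ is large, a general point of $\CA$ with a prescribed jet at $0$ is transversal away from $0$ \cite[\S3]{Yu26}.

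The stack $\CP_a$ is connected for $a$ near $a_0$. Otherwise $a_0$ would come from a proper endoscopic group \cite[\S6.3]{Ng10}. Its discriminant would then contain twice a divisor of degree $\ge\deg\CL$ \cite[\S1.10]{Ng10}, while its only multiple zero has order $N$.

Let $\CM$ be the stack of Higgs bundles with a compatible Borel reduction at $0$. It maps to $\tilde\CA=\CA\times_\Lc\Lt$, and we call this map $f$. A linear splitting of the evaluation at $0$ gives $\tilde\CA=\CA_0\times\Lt$. Put $\CK=Rf_*\Q$. Let $\bV$ be the local system $R^1f_*\Q$ on the locus where $a$ is everywhere transversal and $a(0)$ is regular. There the fibers are $\CP_a$-torsors, whose coarse spaces are abelian varieties.

\begin{fact}\label{facts} Over a Zariski neighborhood of $a_0$ the following hold; see \cite[\S3]{Yu26}.

(i) The stack $\CM$ is smooth and Deligne--Mumford, $f$ is proper, and $\CK\cong\bigoplus_k\CK_k[-k]$, where $\CK_k$ is the intersection complex of $\wedge^k\bV$, starting in degree $0$ \textup{(\cite{Ng10}, \cite[Cor.~2.2.4]{Yu12})}.

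(ii) The fiber $\CM_{a_0}$ is homeomorphic to the quotient of $\CP_{a_0}\times\CX_\gamma$ by the local Picard group \textup{(\cite[Prop.~4.15.1]{Ng10}, \cite[Prop.~2.4.1]{Yu11})}.

(iii) The determinant class $L\in H^2(\CM)$, pulled back from the stack of bundles, is a polarization on the above abelian varieties \cite{Fa93}.
\end{fact}

The affine part of $\CP_{a_0}$ is unipotent of dimension $d$. So by (ii)
\begin{equation}\label{prod}
H^*(\CM_{a_0})=H^*(\CP_{a_0})\otimes H_\gamma,
\end{equation}
where the first factor is an exterior algebra on $2(\dim\CP_{a_0}-d)$ classes of degree $1$. The gluing map $\iota:\CX_\gamma\to\CM_{a_0}$ induces the projection to $H_\gamma$. Let $P_kH^*(\CM_{a_0})$ be the cohomology of the stalk of ${}^p\tau_{\le k+\dim\CA}\CK$, and define
\[P_kH_\gamma=\iota^*P_kH^*(\CM_{a_0}).\]
Using $\CA$ as the base gives the same filtration, since $\tilde\CA\to\CA$ is finite.

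The map $\CM\to\Lt$ is smooth. Indeed, obstructions to smoothness of the evaluation map to $[\Lg/G]$ are dual to sections of the adjoint bundle, twisted by $\omega_{\mathsf C}\otimes\CL^{-1}(0)$, that commute with the Higgs field. These vanish as in \cite[\S4.14]{Ng10}. So the $\CK_k$ have no vanishing cycles along any line in $\Lt$.

Take a small closed ball $V_0\subset\CA_0$ around $a_0$, and then a much smaller $\tau_1$ on a general ray in $\La$. Put $V^+=V_0\times[0,\tau_1]$ and $V=V_0\times\{\tau_1\}$. By the above, restriction identifies the cohomology of $\CK_k$ on $V^+$, at $a_0$, on $V$ and on the interior of $V$. As $\tau_1$ is general, $\CK_k$ is still an intersection complex on that interior. Let $V^\circ$ be its transversal locus.

\begin{lemma}\label{mono} We have $H^1_\gamma=0$. On $V^\circ$ we have $\bV=\bE\oplus H^1(\CM_{a_0})$, where the second summand is the invariant part. The summand $\bE$ has rank $2d$ and is spanned by the images of $\mathsf T-1$, for monodromy operators $\mathsf T$ with $\rank(\mathsf T-1)=1$.
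\end{lemma}

\begin{proof} Let $\Lt_a$ be the sheaf on $\mathsf C$ of $W$-equivariant locally constant maps from the cameral curve to $X_*(T)\otimes\Q$. For transversal $a$ one has $\bV_a\cong H^1(\mathsf C,\Lt_a)$ \cite[\S4.12]{Ng10}. Let $D=\{|t|\le1\}$. As $\Lt^w=0$, the sheaf $\Lt_a$ has no cohomology on $\partial D$. So for all $a$ near $a_0$,
\[H^1(\mathsf C,\Lt_a)=H^1(D,\Lt_a)\oplus H^1(\mathsf C\smallsetminus D,\Lt_a).\]
The second summand is constant. The first, $\bE$, vanishes at $a_0$, and has rank $N-\rank G=2d$ for transversal $a$ by an Euler characteristic count.

By Fact \ref{facts}(i), the invariants on $V^\circ$ are $H^1(\CM_{a_0})$. Springer fibers are connected and have no $H^1$, so these classes come from the ordinary Hitchin fiber. They are thus invariant on the transversal locus of a whole neighborhood of $a_0$ in $\CA$. The universal cameral curve is smooth, so by the local invariant cycle theorem \cite[6.2.9]{BBD} they lie in the second summand. Comparing dimensions with (\ref{prod}) gives $H^1_\gamma=0$.

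As $\bV$ is self-dual and $V$ is simply connected, $\bE$ is spanned by the images of $\mathsf T-1$ for meridians $\mathsf T$. The discriminant in $\Lc$ has multiplicity two at the generic points of its singular locus. So contact of order $\ge2$, respectively $\ge3$, at a given point is a condition of codimension $2$, respectively $3$, on jets. Hence along a meridian just two branch points collide, inside a small disc $D'$. Then $\mathsf T-1$ factors through $H^1(D',\Lt_a)$, which has dimension $2-\rank G+\dim H^0(D',\Lt_a)\le1$.
\end{proof}

\section{A Frobenius on the Hitchin complex}\label{secFr}

Cohomology now has coefficients in $\Ql$. The analytic input is the following.

\begin{proposition}\label{list} There are $0<\delta<\epsilon/2$, a number $R_0$, and continuous maps
\begin{align*}
\St&:\{X\in\CE^4\mid|\inv(X)-a_0|\le\delta\}/T_c\times[R_0,\infty)\longrightarrow\CY,\\
Q&:\{(b,a,R)\in\CY\times\mathbf A^4\times[R_0,\infty)\mid\|b\|\le\epsilon R,\ |a-a_0|\le\epsilon\}\longrightarrow\bar\CN^1,
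\end{align*}
the second with image in the domain of $\rho$, having these properties.
\begin{enumerate}
\item[(A1)] $\|\St(X,R)\|\le\epsilon R/2$.
\item[(A2)] $\St(\cdot,R):\CX_\gamma/A\to\CY$ is a homotopy equivalence. Followed by $\rho Q(\cdot,a_0,R)$, it is homotopic to the identity. We use it to identify $H^*(\CY)$ with $H_\gamma$.
\item[(A3)] If $\xi\in H^2_\gamma$ comes from $G((t))/I$, then $\Fr(\xi)-q^2\xi$ is a combination of Chern classes of the tautological $T$-torsor.
\item[(A4)] Let $R_i,R_i'\to\infty$, $\inv(X_i)\to a$ and $a_i'\to a$. Let $(b_i',s_i')\in\CY\times\Gm$ with $|s_i'|=e^{-R_i'}$. Suppose that for every $F\in k_0[\CY\times\Gm]$,
\[\lim|F(\St(X_i,R_i),e^{-R_i})|^{1/R_i}=\lim|F(b_i',s_i')|^{1/R_i'}.\]
Then $\inv Q(b_i',a_i',R_i')\to a$.
\end{enumerate}
\end{proposition}

We postpone the proof to Section \ref{secWKB}. Our goal in this section is

\begin{proposition}\label{endo} For $V$ small enough, $\CK|_V$ has an endomorphism $\Theta$ such that

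(a) the stalk of $\Theta$ at some point of $V^\circ$ is a ring homomorphism;

(b) on $H^*(V,\CK)=H^*(\CM_{a_0})$ one has $\Theta=\pi^*\circ\Fr\circ\iota^*$, where $\pi^*$ is a section of $\iota^*$.
\end{proposition}

\begin{lemma}\label{imply} Propositions \ref{list} and \ref{endo} imply Theorem \ref{main}.
\end{lemma}

\begin{proof} Let $\Theta_1$ be the induced endomorphism of $\bV$. It preserves $\bE$, and it kills $H^1(\CM_{a_0})$ because $H^1_\gamma=0$. By (a), $\Theta$ acts on $\wedge^k\bV$ as $\wedge^k\Theta_1$.

By (b), (A3) and (\ref{prod}), $\Theta L-q^2L$ is a sum of Chern classes and an element of $\wedge^2H^1(\CM_{a_0})$. The Chern classes vanish on the fibers over $V^\circ$, since there the $T$-torsor is given by a homomorphism $\CP_a\to BT$. Thus $\Theta_1|_\bE$ is a similitude with multiplier $q^2$ for the symplectic form defined by $L$. It commutes with each rank one operator $\mathsf T-1$, which is a multiple of $\langle v,\cdot\rangle v$. So $\Theta_1v=cv$ and $\langle v,\Theta_1\cdot\rangle=c\langle v,\cdot\rangle$ for one scalar $c$, which forces $c^2=q^2$. By Lemma \ref{mono}, $\Theta_1^2=q^2$ on $\bE$.

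On the interior of $V$, the map $\Theta$ preserves the perverse truncations. Its action on $\CK_k$ is determined on $V^\circ$, so it satisfies $\Theta(\Theta^2-q^{2k})=0$ there. By (b), $\Fr$ preserves $P_\bullet H_\gamma$ and, being invertible, satisfies $\Fr^2=q^{2k}$ on $\operatorname{Gr}^P_kH_\gamma$. The description of $\mathsf W_\bullet$ in Section \ref{secbraid} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{endo}] Let $M$ be the coarse space of $\CM$. Restriction to discs embeds $V^+$ in each $\mathbf A^r$.

\emph{Step 1: restriction and gluing.} A point of $\CM_{V^+}$ together with an equivariant reduction to $K$ over $\partial D_4$ determines a point of $\CE^4/T_c$, by using holomorphic frames that are unitary on the boundary. The reductions form a geodesically convex set, so they can be chosen continuously over $M_{V^+}$. Composing with $\St$ gives
\[\pi:M_{V^+}\times[R_0,\infty)\to\CY.\]
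The map of Lemma \ref{normal}(iii) arises from another choice of reductions, so $\iota^*\pi^*$ is the identity of $H_\gamma$.

Next fix a local section of the ordinary Hitchin map through a regular point over $a_0$, with eigenframes on $\partial D_1$. Any $X\in\CN^1_{V^+}$ with a parallel eigenframe can be glued to it along $\partial D_1$. Such pairs, modulo $T_c$, form a space that maps to $M_{V^+}$ and whose quotient by $A$ is $\bar\CN^1_{V^+}$. Pulling back and averaging over $A$ gives maps
\[\gl^*:R\Gamma(M_C)\to R\Gamma(\bar\CN^1_C),\]
functorial in closed $C\subset V^+$. Changing the frame by an element of $A$ changes the glued bundle by a section of $\CP$, whose fibers are connected. So for contractible $C\subset V^\circ$ the averaging has no effect, and $\gl^*$ is multiplicative on cohomology.

Over $a_0$ we have $\gl^*=\iota^*$, as parallel frames are homotopic to polynomial ones. By Lemma \ref{normal}(ii) and continuity of sheaf cohomology, we may take $V^+$ so small that
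\begin{equation}\label{glrho}
\gl^*c=\rho^*\iota^*c\ \text{ on }\bar\CN^1_{V^+}\quad\text{for all }c\in H^*(\CM_{a_0}).
\end{equation}

\emph{Step 2: thickening.} Triangulate $V$ compatibly with $\CK$ and $V^\circ$. For a vertex $i$, let $V_i$ be the compact set where the $i$th barycentric coordinate is at least $1/(\dim_\R V+2)$. For a simplex $J$ put $V_J=\bigcap_{i\in J}V_i$, and use the same notation for other families indexed by vertices. Complexes constructible for the triangulation are equivalent to complexes of representations of the poset of simplices \cite[\S8.1]{KS90}. Under this equivalence $\CK|_V$ is the diagram $J\mapsto R\Gamma(M_{V_J})$.

Let $O_i$ run over the open neighborhoods of $V_i$ in $\mathbf A^1$. By Lemma \ref{normal}(ii), $R\Gamma(\bar\CN^1_{V_J})$ is the filtered colimit of the $R\Gamma(\bar\CN^1_{O_J})$. A diagram on a finite poset with finite-dimensional cohomology is perfect. So for small $O_i$ the map $\gl^*$ lifts to a morphism of diagrams
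\begin{equation}\label{lift}
R\Gamma(M_{V_J})\to R\Gamma(\bar\CN^1_{O_J}).
\end{equation}
After shrinking the $O_i$, it is multiplicative on cohomology for a chosen $J$ with $V_J\subset V^\circ$. By (\ref{glrho}) we may also assume that it takes each global class $c$ to $\rho^*\iota^*c$.

\emph{Step 3: algebraic tubes.} Identify $\CA_0\times\{\tau_1\}$ with $\R^{n'}$, and put $\CY'=\CY\times\Gm\times\Gm^{n'}$. For $y=(b,s,\mathbf s)$ with $|s|<1$, put $R=-\log|s|$ and
\[Q'(y)=Q(b,R^{-1}\log|\mathbf s|,R),\qquad\Log(y)=\bigl(|F(y)|^{1/R}\bigr)_{F\in k_0[\CY']}.\]
The map $\Log$ takes values in a countable product of copies of $[0,\infty]$. For $p\in M_V$ put $\pi'(p,R)=(\pi(p,R),e^{-R},e^{Rf(p)})$.

Let $\Sigma_i$ be the compact set of limit points of $\Log\pi'(p,R)$ for $p\in M_{V_i}$ and $R\to\infty$. By (A1) and (A4), if $R\to\infty$ and $\Log(y)$ tends to a point of $\Sigma_i$, then $Q'(y)$ is eventually defined and its invariant tends to a point of $V_i$. So $\Sigma_i$ is covered by finitely many basic open boxes such that $Q'(y)\in\bar\CN^1_{O_i}$ whenever $R$ is large and $\Log(y)$ lies in one of them. Replacing functions $F$ by functions $F^ks^l$, we can describe each box by finitely many conditions $|F(y)|<1$ or $|F(y)|>1$.

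Choose a projective compactification $j:\CY'\to\bar\CY'$ over $k_0$ on which $s$ and these finitely many $F$ extend to maps to $\mathbb P^1$. To a box attach the closed subset where $s=0$ and where each of its functions is $0$ or $\infty$, according to its inequality. Let $Z_i$ be the union of these subsets. Then
\begin{itemize}
\item $Z_i$ is defined over $k_0$;
\item $Q'$ maps the intersection of $\CY'$ with a neighborhood of $Z_i(\C)$ into $\bar\CN^1_{O_i}$;
\item every neighborhood of $Z_i(\C)$ contains $\pi'(M_{V_i}\times[R,\infty))$ for large $R$.
\end{itemize}
We therefore get morphisms of diagrams
\[R\Gamma(\bar\CN^1_{O_J})\xrightarrow{Q'^*}R\Gamma(Z_J,Rj_*\Ql)\xrightarrow{\Fr}R\Gamma(Z_J,Rj_*\Ql)\xrightarrow{\pi'^*}R\Gamma(M_{V_J}).\]
The middle one comes from Artin's comparison with \'etale cohomology. All three are multiplicative on cohomology. Let $\Theta$ be their composite with (\ref{lift}). Then (a) holds.

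The domain of $Q$ projects to $\CY$ by a homotopy equivalence. By (A2), $Q^*\rho^*\iota^*c$ is thus the pullback of $\iota^*c\in H^*(\CY)$. Pullback from $\CY$ to the tubes commutes with $\Fr$. Hence $\Theta c=\pi^*\Fr\,\iota^*c$, which is (b).
\end{proof}

\section{Implementation of the WKB method}\label{secWKB}

We now prove Proposition \ref{list}. If $u\in\CH^r$ corresponds to $RX$, put $\inv_R(u)=\inv(X)$. We often consider sequences with $R\to\infty$, suppress the index, and take limits along a non-principal ultrafilter. A quantity is \emph{moderate} if it is at most $e^{o(R)}$, and \emph{negligible} if it is $O(e^{-cR})$ for some $c>0$. Uniform statements follow from statements about all sequences by contradiction. Note that $\dist(go,o)$ is comparable to the logarithm of the operator norm of $g\in G$.

The first lemma is a form of the asymptotic decoupling in \cite[\S2]{Mo16}.

\begin{lemma}\label{dec} Let $u$ be harmonic on an open set, with $z\varphi$ conjugate to $R\lambda'$, where $\lambda'$ is holomorphic with values in a fixed compact set of regular elements of $\Lt$. Let $\phi'=\re\int\lambda'dz/z$. On a fixed compact subset not containing $0$, and for large $R$, the map $u$ has a canonical lift to $G/T_c$ whose local sections $k$ satisfy
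\[k^{-1}dk=R\,d\phi'+\omega_0+E,\qquad\omega_0\in\Lie T_c,\quad|E|\le e^{-cR}.\]
Here $c>0$ does not depend on $u$ or $\lambda'$.
\end{lemma}

\begin{proof} Simpson's main estimate \cite[\S2]{Si90}, \cite[\S2]{Mo16} gives $|\varphi|\le CR$ on compact sets. So the point $y(z)\in G/T$ with $\Ad(y)R\lambda'=z\varphi$ stays in a compact set. For $\xi\in\La$, the section $s=\Ad(y)\xi$ is holomorphic and commutes with $\varphi$. By (\ref{Hit}),
\[\nabla_{\bar z}\nabla_zs=\tfrac14[\varphi,[\varphi^*,s]],\qquad\Delta|s|^2=4|\nabla_zs|^2+|[\varphi^*,s]|^2.\]
At a given point, choose $k$ so that $y\in B/T$. Then $s=\xi+s'$ with $s'\in\Lie U$ and $|s'|^2=|s|^2-|\xi|^2$. On $\Lg/(\Lie B)^*$ the operator $\operatorname{ad}\varphi^*$ has an inverse of norm $O(1/R)$. Hence
\[\Delta|s'|^2\ge c'R^2|s'|^2+4|\nabla_zs|^2.\]
By comparison with hyperbolic cosines, $s'$ is exponentially small on a smaller set. Integrating against a cutoff gives the same for the $L^2$ norm of $\nabla_zs$. Now $[\varphi^*,s]$ and the curvature are exponentially small, so $\omega$ is bounded in a radial gauge. The $L^p$ estimates for $\bar\partial$, with $p=2$ and then $p=4$, show that $\nabla_zs$ is uniformly exponentially small.

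Thus $y$ is exponentially close to $K/T_c$ and has exponentially small covariant derivative. Project it to $K/T_c$ by the $K\times W$-equivariant Mostow retraction, and choose $k$ so that the projection is the base point.
\end{proof}

We call such $k$ \emph{adapted}. Suppose that $g\in G$ is constant and $k\exp\eta=g\exp(R\phi'+\psi)$, with $\eta\in\Lt^\perp$ small and $\psi\in\Lt$. Since $T$ acts linearly on $\eta$, we have
\begin{equation}\label{ode}
d\eta=-[R\,d\phi'+\omega_0,\eta]+\mathsf N_1(\eta)E,\qquad d\psi=\omega_0+\mathsf N_2(\eta)E,
\end{equation}
where $\mathsf N_1,\mathsf N_2$ are fixed smooth matrix functions.

A \emph{model} for $a$ on an open set is a sequence of harmonic maps $h\exp(R\phi')o$. Here $h$ is a sequence in $G$, and $\phi'=\re\int\lambda'dz/z$ for a fixed holomorphic lift $\lambda'$ of $a$.

\begin{lemma}\label{chart} Let $\inv_R(u)\to a$, and let $z_0\ne0$ be an interior point where $a$ is regular. On a neighborhood of $z_0$ there is a model $h\exp(R\phi')o$ at distance $o(R)$ from $u$, such that $k^{-1}hT$ is at negligible distance from the base point of $G/T$.
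\end{lemma}

\begin{proof} Choose a direction in which $d\phi'$ is regular at $z_0$, and let $B^\pm$ be the corresponding opposite Borel subgroups. Take points $z_-$ and $z_+$ slightly before and after $z_0$ in this direction. For $z$ near $z_0$, the form $d\phi'$ is strictly dominant along the segments from $z_-$ to $z$ and from $z$ to $z_+$.

Along the first segment write $k^{-1}k(z_-)B^-=\exp(\eta)B^-$, with $\eta$ in the nilradical of $\Lie B^+$. Then $\eta$ starts at $0$ and satisfies an equation like (\ref{ode}) with contracting linear part, so it stays negligible. Likewise $k(z)^{-1}k(z_+)B^+$ is negligibly close to $B^+$. As $G/T$ is open in $G/B^+\times G/B^-$, the two flags $k(z_\pm)B^\pm$ define the required $hT$. By the second equation of (\ref{ode}), a suitable representative $h$ gives the model.
\end{proof}

\subsection*{Construction of $\St$} Let $u\in\CH^4$ with $a=\inv_R(u)$ near $a_0$. Let $I_j=\Omega_j\cap\partial D_2$, with initial point $z_j$. On $\partial D_2$ choose an adapted $k$ satisfying (\ref{equiv}) and $\omega_0=0$. It is unique up to $A$. We look for cosets $g_jT$ with $g_{j-1}^{-1}g_j\in U_jT$ such that $k^{-1}g_jT=\exp(\eta)T$ on $I_j$, with $\eta$ small.

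On each arc $\eta$ must solve (\ref{ode}). At $z_j$, the condition on its one-sided values $\eta^\pm$ defines a submanifold tangent to $\{\eta^+-\eta^-\in\Lie U_j\}$. So it says that, for $\alpha\notin\Phi_j$, the jump $\eta^+_\alpha-\eta^-_\alpha$ is a given function of $\eta^\pm$ vanishing to second order. We also prescribe the numbers
\[\kappa=\bigl(\eta^-_\alpha(z_j)\bigr)_{-\alpha\in\Phi_j}.\]

Consider the linear problem in which the inhomogeneous term, the jumps and $\kappa$ are given. The component $\eta_\alpha$ is prescribed at each minimum of $\alpha\phi$ and may jump freely at each maximum. By (S1) it is found uniquely by integrating from each minimum to the two adjacent maxima. The function $e^{-R\alpha\phi}$ decreases along these paths. So the solution operator has sup norm at most $Ce^{C|a-a_0|R}$.

Put $\varrho=C_1^{-1}e^{-C|a-a_0|R}$ with $C_1$ large. If $|E|,|\kappa|\le\varrho^2$, the contraction principle gives a unique solution of the nonlinear problem with $|\eta|\le\varrho$. It is continuous in the data, has size $O(\varrho^{-1}(|E|+|\kappa|))$, and is equivariant when $\kappa$ is. By Lemma \ref{dec} this applies with $\kappa=0$ once $|a-a_0|$ is small and $R$ is large, and then $\eta$ is negligible.

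Choose representatives with $g_{j-1}^{-1}g_j\in U_j$. The variation of $\psi$ in (\ref{ode}), including its jumps, is negligible. Since $1-w$ is invertible, a unique common right translation by $T$ makes $\psi$ negligible and $w$-equivariant. Then $(g_j)\in\tilde\CB$, and
\begin{equation}\label{shadow}
k^{-1}g_j\exp(R\phi_a)-1\ \text{ is negligible on }I_j.
\end{equation}
If $u$ corresponds to $RX$, let $\St(X,R)$ be the image of $(g_j)$ in $\CY$. The same construction on $\partial D_{1/2}$ defines a map $\St'$ for $X\in\CE^1$.

\begin{lemma}\label{mod} If $\inv_R(u)\to a_0$, then the $v_j=g_{j-1}^{-1}g_j$ are moderate.
\end{lemma}

\begin{proof} For a sequence $g$ in $G$ put $g^z=e^{-R\phi(z)}ge^{R\phi(z)}$ and $c_\nu(g)=\lim R^{-1}\log|g_\nu|$. The component $g^z_\nu$ is moderate if and only if $\nu\phi(z)\ge c_\nu(g)$, and negligible if and only if the inequality is strict. Let $Z_j$ be the set of $z\ne0$ with $\dist(u(z),g_je^{R\phi(z)}o)=o(R)$. If $h$ is as in Lemma \ref{chart}, then locally
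\begin{equation}\label{Zj}
Z_j=\{z\mid\nu\phi(z)\ge c_\nu(h^{-1}g_j)\text{ for all }\nu\in\Psi\}.
\end{equation}
In particular $Z_j$ is closed. We claim that $Z_j\supset\Omega_j\cap\partial D_r$ for all $j$ and all $0<r\le2$. This holds for $r=2$ by (\ref{shadow}). Assuming it for $r$, it suffices to prove it for slightly smaller radii.

Let $z_0\in\Gamma_j\cap\partial D_r$. Put $g=h^{-1}g_{j-1}$ and $g'=gv_j$, and estimate components after applying $(\cdot)^{z_0}$. The inequalities in (\ref{Zj}) hold for $g$ and $g^{-1}$ on the arc just before $z_0$, and for $g'$ on the arc just after $z_0$. So $g_\nu$ is negligible if $\partial_\theta\nu\phi(z_0)>0$, and $g'_\nu$ is negligible if $\partial_\theta\nu\phi(z_0)<0$. The matrix $v_j$ is moderate and has only weights with $\partial_\theta\nu\phi(z_0)=0$. Hence $g'_\nu$ is negligible whenever $\nu\lambda(z_0)\notin\R$. If $\nu\lambda(z_0)>0$, then $z_0$ is a strict maximum of $\nu\phi$ on the circle, so both $(g^{-1})_\nu$ and $g'_\nu$ are negligible.

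Every nonzero weight $\nu$ of $v_j$ has $\nu\lambda(z_0)>0$. So each term of
\[(v_j)_\nu=\sum_{\nu_1+\nu_2=\nu}(g^{-1})_{\nu_1}g'_{\nu_2}\]
is negligible. Therefore $v_j^z$ is moderate for all $z$ near $z_0$, and $Z_{j-1}=Z_j$ there. It follows that $Z_j$ contains an open arc around every point $z_1\in\Omega_j\cap\partial D_r$.

Suppose that one of the inequalities (\ref{Zj}) is an equality at $z_1$. Then $z_1$ is a local minimum of $\nu\phi$ on the circle. By (S1) and (\ref{polar}), either $\nu\phi\equiv0$, or $\nu\phi$ increases toward the origin near $z_1$. So $Z_j$ contains all points of $D_r$ near $z_1$, and the claim follows by compactness. Thus $v_j^z$ is moderate for $z\in\Gamma_j$ arbitrarily close to $0$, whence $c_\nu(v_j)\le0$.
\end{proof}

\begin{lemma}\label{rigid} Let $a\in\mathbf A^4$ have exponent $\tau$, and let $u\in\CH^2$ have exponent $R\tau+o(R)$. Cover the complement in $D_2$ of a finite set of interior points, including $0$, by relatively open sets $O_i$ carrying models $u_i$ for $a$. Assume that
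\begin{enumerate}
\item $\dist(u_i,u_k)=o(R)$ on $O_i\cap O_k$;
\item $\dist(u,u_i)=o(R)$ locally uniformly on $O_i\cap\partial D_2$;
\item $\lim R^{-1}\dist(u_i(z),|z|^{R\tau}o)$ is bounded independently of $i$ and $z$.
\end{enumerate}
Then $\dist(u,u_i)=o(R)$ on $O_i$, and $\inv_R(u)\to a$ on compact subsets of the open disc.
\end{lemma}

\begin{proof} By (2), (3) and the maximum principle, $\lim R^{-1}\dist(u,|z|^{R\tau}o)$ is bounded. Hence $|du|=O(R)$ locally in the punctured interior. The functions $\lim R^{-1}\dist(u,u_i)$ glue to a bounded continuous subharmonic function off a finite set. By (2) and harmonic majorants on half-discs, it tends to $0$ at the boundary. So it vanishes.

By (\ref{convex}), $R^{-1}(du-\mathsf P\,du_i)\to0$ locally in $L^2$. Parallel transport preserves $\chi$, so $\inv_R(u)\to a$ on an open set. These holomorphic maps are locally bounded on the disc, and Vitali's theorem applies.
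\end{proof}

\subsection*{Construction of $Q$} Let $(g_j)\in\tilde\CB$ lie over $b$. Take the path $g_j\exp(R\phi_a)o$ on $I_j$. Near each $z_j$, pass from one path to the next by geodesic interpolation. We do this equivariantly, on fixed short arcs where $\alpha\phi>0$ for $\alpha\in\Phi_j$. If $\epsilon$ is small, the two paths are at bounded distance on these arcs. Let $u\in\CH^2$ have this boundary loop and exponent $R\tau$, where $\tau$ is the exponent of $a$. If $u|_{D_1}$ corresponds to $RX$, put $Q(b,a,R)=\nor(X)$. This does not depend on the lift $(g_j)$.

Suppose that $\|b\|=o(R)$ and $a\to a_0$. We can choose the $g_j$ moderate. The maps $g_j\exp(R\phi)o$, on slight enlargements of the sectors $\Omega_j$, then satisfy the hypotheses of Lemma \ref{rigid} by (S2). Hence
\begin{equation}\label{cone}
\inv_R(u)\to a_0,\qquad\dist(u,g_je^{R\phi}o)=o(R)\text{ near }\Omega_j.
\end{equation}
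The same holds for any boundary loop at distance $o(R)$ from ours. By Lemma \ref{normal}(ii), for small $\epsilon$ and large $R_0$ the map $Q$ is defined and lands in the domain of $\rho$. By Lemma \ref{mod}, (A1) then holds for small $\delta$ and large $R_0$.

\begin{proof}[Proof of (A2)] Consider
\[\bar\CN^4_{a_0}\xrightarrow{\ \St\ }\{\|b\|\le\epsilon R\}\xrightarrow{\ \rho Q\ }\bar\CN^1_{a_0}\xrightarrow{\ \St'\ }\CY.\]
It suffices to show, for large $R$, that the first composite is homotopic to the identity of $\CX_\gamma/A$ and that the second is a homotopy equivalence. All three maps are then homotopy equivalences.

Let $u$ correspond to $RX$, with $X\in\CN^4_{a_0}$. By (\ref{shadow}), $u|_{\partial D_2}$ is at bounded distance from the loop that defines $Q(\St(X,R),a_0,R)$. Join the two loops geodesically, and fill in each intermediate loop with exponent $0$. By Lemma \ref{mod} and (\ref{cone}), the invariants of the fillings tend uniformly to $a_0$. So $\rho\circ\nor$ can be applied throughout. Proposition \ref{Dir}(ii) and Lemma \ref{normal}(iii) give the first claim.

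For the second, let $b$ range over a fixed compact deformation retract of $\CY$. Let $u$ and $X$ be as in the construction of $Q$, with $a=a_0$. The path from $X$ to $\nor(X)$, followed by the segment to $\rho\nor(X)$, lies in the domain of $\St'$. So we must compare $\St'(X,R)$ with $b$.

Let $z_0\in\Omega_j\cap\partial D_{1/2}$, take $h$ from Lemma \ref{chart}, and put $g=h^{-1}g_j$. By (\ref{cone}), $g^z$ is moderate for all $z$ near $z_0$. A non-constant harmonic function has no local minimum, so $g^z_\nu$ is negligible near $z_0$ unless $\nu\lambda\equiv0$. Hence $\Ad(g^z)$ moves the regular element $\lambda(z_0)$ by a negligible amount. By Lemma \ref{chart} the same is true of $\Ad(k^{-1}g_j)$, so $k^{-1}g_jT$ is negligibly close to the base point.

Thus $(g_jT)$ is the unique small solution of the problem that defines $\St'$, for a negligible value of $\kappa$. Here $\varrho^{-1}$ is moderate. Scaling $\kappa$ to $0$ gives a homotopy from $b$ to $\St'(X,R)$.
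\end{proof}

\begin{proof}[Proof of (A3)] Let $g\in\tilde\CX_\gamma$, and let $u,e$ correspond to $R\Ad(g)\lambda$. Exactly one of the $|A|$ choices of $k$ on $\partial D_2$ differs from $k_ueg$ by a small factor and an equivariantly null-homotopic loop in $T$. This lifts $\St$ to a $T_c\times A$-equivariant map $\tilde\CX_\gamma\to\exp(\La)\backslash\tilde\CB$. By (A2) and the Leray spectral sequence, it is an isomorphism on $A$-invariant cohomology. The kernel of $H^2(\CX_\gamma)\to H^2(\tilde\CX_\gamma)$ is spanned by the Chern classes. So it suffices to show that $\Fr$ multiplies the pullback of $\xi$ by $q^2$.

That pullback comes from the loop group, so it is the transgression of a class in $H^3(G)$ along the family of loops $g$. This family is homotopic to $k_ueg$, since $k_u$ takes values in a contractible set and $e$ extends over the disc. It is therefore homotopic to $k$. By (\ref{shadow}), after contracting the factor $\exp(R\phi)$, it is homotopic to the family of polygons with sides $s\mapsto g_{j-1}\exp(s\log v_j)$.

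The polygons define a morphism $\tilde\CB\times\Pi\to G$ over $k_0$, where $\Pi$ is a cycle of affine lines. Since $H^3(G)=\Ql(-2)$ and $H^1(\Pi)=\Ql$, the transgression has $\Fr$-eigenvalue $q^2$.
\end{proof}

\begin{proof}[Proof of (A4)] Let $u$ correspond to $RX$ and put $b=\St(X,R)$. After translating by $T$, we may assume that its Stokes data $g_j$ are $e^{O(R)}$. Cover the points of $D_2\smallsetminus0$ where $a$ is regular by countably many sets $O_i$ with models $u_i=h_i\exp(R\phi_i)o$ as in Lemma \ref{chart}. They satisfy (1) and (3) of Lemma \ref{rigid}, the latter by the maximum principle. By (\ref{shadow}), $u_i$ is at distance $o(R)$ from $g_j\exp(R\phi_a)o$ on $O_i\cap I_j$.

The sequences of size $e^{O(R)}$ form a valuation ring in the ultrapower of $\C$. Its residue field $\mathbb K$ is algebraically closed and carries the non-archimedean absolute value $\lim|\cdot|^{1/R}$. Define $\mathbb K'$ in the same way from $R'$. By hypothesis, $(b,e^{-R})$ and $(b',s')$ satisfy the same quantifier-free formulas over $k_0$. By quantifier elimination for algebraically closed valued fields \cite{Ro56}, they satisfy the same formulas.

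Consider the absolute values in $\mathbb K$ of the matrix entries of $g^{-1}\tilde g$, for $g,\tilde g$ among $1$, the $g_j$ and the $h_i$. Take finitely many upper bounds for them by rational powers of $|e^{-R}|$. The existence of a point of $\tilde\CB$ over $b$ and of elements $h_i$ obeying these bounds is a formula, so it also holds for $(b',s')$. Points of $T(\mathbb K')$ and $G(\mathbb K')$ lift to sequences, and the fibers of $\tilde\CB\to\CY$ are $T\times A$-orbits. A diagonal argument therefore gives sequences $(g_j')\in\tilde\CB$ over $b'$ and $h_i'\in G$, for which all these absolute values are at most the original ones.

Distances are comparable to logarithms of matrix norms. So for $p,\tilde p\in\La$,
\[\lim R'^{-1}\dist(g'e^{R'p}o,\tilde g'e^{R'\tilde p}o)\le C\lim R^{-1}\dist(ge^{Rp}o,\tilde ge^{R\tilde p}o).\]
Hence the models $h_i'\exp(R'\phi_i)o$ satisfy (1)--(3) of Lemma \ref{rigid} for the harmonic map that defines $Q(b',a',R')$. Its invariant thus tends to $a$.
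\end{proof}

This completes the proofs of Proposition \ref{list} and Theorem \ref{main}.

\section{Components and Lusztig varieties}\label{seccomp}

The proof of Lemma \ref{imply} identifies $\operatorname{Gr}^P_kH_\gamma^j$ with the part of $H^{j-k}(V,\CK_k)$ on which $\Theta$ is invertible. This is the intersection cohomology of $\wedge^k\bE$ in degree $j-k$. As $\bE$ is symplectic of rank $2d$,
\begin{equation}\label{sym}
\dim\operatorname{Gr}^P_kH^j_\gamma=\dim\operatorname{Gr}^P_{2d-k}H_\gamma^{j+2d-2k}.
\end{equation}
The next lemma uses the argument of He and Lusztig \cite{HL12}.

\begin{lemma}\label{cross} We have $[\CB_\beta/A]\cong[Y_\beta/T]$.
\end{lemma}

\begin{proof} Let $\mathbf m(c)$ be the product defining $\CB_\beta$. Fixing $B_0=B$ presents $[Y_\beta/T]$ as the quotient by $B$ of the pairs $(c,b)\in\C^N\times B$ with $\mathbf m(c)b$ conjugate to $\sigma$. An element of $B$ acts by conjugation, being moved from left to right through the factors of $\mathbf m(c)$. Since $1-w$ is an isogeny of $T$, we may restrict to $b\in U$ and to the group $AU$.

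It remains to see that $(v,c)\mapsto v\cdot(c,1)$ is an isomorphism $U\times\C^N\to\C^N\times U$. By the Ax--Grothendieck theorem, injectivity suffices. If $v\cdot(c,1)=(c',1)$, then $v$ comes out unchanged after passing through $\beta$, hence through $\beta^{2m}$. In the positive braid monoid, $\beta^{2m}$ is the full twist times the braid of $z^{-1}\lambda(z^2)$, so it begins with the longest element of $W$. Every $v\in U$ becomes $1$ on passing through the longest element. So $v=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}] (iii) The graph of $\sigma$ is transversal to the $G$-orbits on pairs of Borel subgroups \cite{Lu80}, so $\bar Y_\beta$ is smooth. By Lemma \ref{cross}, the image in question is $\bigoplus_j\operatorname{Gr}^{\mathsf W}_jH^j(\CY)$. By Theorem \ref{main} this is $\bigoplus_k\operatorname{Gr}^P_kH_\gamma^{2k}$, and by (\ref{sym}) it has dimension $\dim H^{2d}_\gamma$.

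(ii) We count the points of $Y_\beta$ over $\mathbb F_q$. For $y\in W$, write the flags in the cell of $y$ as $vyB$ with $v\in U\cap yU^-y^{-1}$. The map $v\mapsto v^{-1}\sigma v\sigma^{-1}$ is a bijection of this group. So the points with $B_0$ in this cell correspond to the galleries of type $\beta$ that start at $yB$ and end in its cell. Their number is the coefficient of $T_y$ in $T_yT_\beta$. Hence $|Y_\beta(\mathbb F_q)|=\operatorname{Tr}(T_\beta\mid\mathbf H_q)$. By Katz's theorem \cite[Appendix]{HR08}, the right side of (ii) is the weight polynomial of $H_c^*(\CY)$. Now apply Poincar\'e duality, Theorem \ref{main} and (\ref{sym}).

(i) The weight filtration and Deligne's splitting of it are multiplicative. For independence, consider the convergent elements of the Cartan subalgebra that are congruent to $\gamma$ to an order high enough to have the same affine Springer fiber. Proposition \ref{list} uses no globalization, so it attaches a filtration $\mathsf W(\gamma')$ on $H_\gamma$ to each such $\gamma'$.

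The arguments of Section \ref{secFr}, with the maps $\St$, $Q$, $\rho$ of $\gamma'$, apply equally when $V_0$ is centered at a globalization of a congruent $\gamma''$ uniformly close to $\gamma'$. Indeed, the homeomorphisms of Lemma \ref{normal}(iii) vary continuously along the segment from $\gamma'$ to $\gamma''$, so $\St$ and $\rho$ induce the same maps on cohomology. Every such globalization thus has $P_k=\mathsf W_{2k}(\gamma')$. Polynomial globalizations on $\mathbb P^1$ approximate any $\gamma'$ uniformly. Hence $\mathsf W(\gamma')$ is locally constant along segments, and so constant.
\end{proof}

For example, let $G=SL_2$ and $N=3$. Then $\CX_\gamma$ is a union of two lines and $\CB_\beta$ is an affine cubic surface. Both sides of (ii) equal $1+q+q^2$, and the two components correspond to the pure classes in degrees $0$ and $2$.

Moving $\sigma$ among regular classes should produce an action of the affine braid group on the cohomology of $\CB_\beta$. We end with a statement that our method does not address.

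\begin{conjecture} Under Theorem \ref{main}, the monodromy in $\sigma$ is Lusztig's action of the affine Weyl group on $H_\gamma$.
\end{conjecture}

\appendix
\section{The Dirichlet problem with a logarithmic pole}\label{app}

We prove Proposition \ref{Dir}, a simple local case of the tame correspondence of \cite{Si90}. We use two existence theorems on a compact annulus. Smooth boundary values in $\bS$ have a unique harmonic extension \cite{Ha75}. A Higgs bundle has a unique metric solving (\ref{Hit}) with given smooth boundary values (\cite[Theorem 2]{Do92}, \cite[\S2]{LM}). The latter holds for $G$ because the heat flow preserves reductions to $G$. In both problems, uniform bounds on the solutions give the usual elliptic estimates.

(i) Solve on annuli with inner boundary value $|z|^\tau o$. The subharmonic function $\dist(u,|z|^\tau o)$ is bounded by its maximum on $\partial D_r$, so we can pass to a limit. A bounded subharmonic function on the punctured disc obeys the maximum principle. This gives uniqueness, and with it equivariance and continuity.

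(ii) Let $u\in\CH^r$ and write $k_u=\exp(\psi)\exp(\eta)$. Use the cylinder coordinates $z=e^{-s+i\theta}$. Then $du$ and all its covariant derivatives are bounded. The function $|\eta|$ is the distance to the flat $\exp(\La)o$ and is bounded. The second variation formula gives $\Delta|\eta|^2\ge c|d\eta|^2$. Since $\sigma$ is regular, $\eta$ has mean zero on circles. So the bounded function $\mathsf n(s)=\int|\eta|^2d\theta$ satisfies $\mathsf n''\ge c\,\mathsf n$ and decays exponentially. By interpolation, so do $\eta$ and its derivatives.

Hence $\omega=O(|z|^{c'-1})$ on the disc for some $c'>0$, locally uniformly in $u$. Thus $\omega$ lies in $L^p$ for some $p>2$, and varies continuously there. So $\nabla_{\bar z}$ has a continuous holomorphic frame $e:D_r\to G$. By \cite[Ch.~8]{PS86} there is exactly one that is unitary on $\partial D_r$ and has $e(0)\in\exp\Lp$. It is equivariant and continuous in $u$. Put $X=\Ad(e^{-1})z\varphi$. This is bounded and holomorphic, and $X(0)\in\Lt$. As $z\to0$, the form $d\psi$ tends to $\re(X(0)dz/z)$. Since $\psi-\tau\log|z|$ is single-valued and bounded, $X(0)=\tau$. The statement on restriction is clear from the construction.

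Conversely, let $X\in\CE^r$. Solve (\ref{Hit}) for $X\,dz/z$ on annuli, with metric $H=1$ on the boundary. As $X(0)\in\La$, we have $[X,X^*]=O(|z|)$. By \cite[Lemma 3.1]{Si88}, $\Delta\log\operatorname{tr}H\ge-C/|z|$ on the disc. So the metrics are uniformly bounded and converge to a bounded solution. It is unique by the same lemma, hence equivariant and continuous in $X$.

Any limit of its translates toward the puncture is a bounded solution on $\C^\times$ for the field $\tau\,dz/z$, where $\tau=X(0)$. Its trace is bounded and subharmonic, hence constant. By the same lemma the limit metric is constant, and by equivariance it lies in $\exp\La$. Thus in the unitary frame given by the square root of $H$, the flat connection is $\tau\,d\log|z|+o(1)$ on the cylinder.

Write this connection as $k^{-1}dk$ on the universal cover. Then $k(\zeta z)=\sigma'k(z)\sigma^{-1}$ for a constant $\sigma'$, and $k^{-1}\sigma'k\to\sigma$. Since $\sigma$ is regular semisimple, a left translation makes $\sigma'=\sigma$. Then $k$ is single-valued and lies in $T\cdot(1+o(1))$. For $u=k\cdot o$, the subharmonic function $\dist(u,|z|^\tau o)$ is $o(|\log|z||)$, hence bounded. So $u\in\CH^r$. The condition $e(0)\in\exp\La$ determines $u$ up to $\exp\La$. The two constructions are mutually inverse by the uniqueness of bounded solutions.\qed

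\begin{thebibliography}{dCHM12}

\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Bez96]{Be96} R. Bezrukavnikov, \emph{The dimension of the fixed point set on affine flag manifolds}, Math. Res. Lett. \textbf{3} (1996), 185--189.

\b\bibitem[BBMY22]{BBMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, and Z. Yun, \emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers}, arXiv:2209.14695.

\bibitem[Boa14]{Bo14} P. Boalch, \emph{Geometry and braiding of Stokes data; fission and wild character varieties}, Ann. of Math. \textbf{179} (2014), 301--365.

\bibitem[dCHM12]{dCHM} M. de Cataldo, T. Hausel, and L. Migliorini, \emph{Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. \textbf{175} (2012), 1329--1407.

\bibitem[Del74]{De74} P. Deligne, \emph{Poids dans la cohomologie des vari\'et\'es alg\'ebriques}, Proc. ICM Vancouver 1974, vol.~1, 79--85.

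\bibitem[Don92]{Do92} S. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. \textbf{8} (1992), 89--122.

\bibitem[Fal93]{Fa93} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993), 507--568.

\bibitem[Ham75]{Ha75} R. Hamilton, \emph{Harmonic maps of manifolds with boundary}, Lecture Notes in Math. 471, Springer, 1975.

\bibitem[HMMS22]{HMMS} T. Hausel, A. Mellit, A. Minets, and O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, preprint, 2022.

\bibitem[HR08]{HR08} T. Hausel and F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, with an appendix by N. Katz, Invent. Math. \textbf{174} (2008), 555--624.

\bibitem[HL12]{HL12} X. He and G. Lusztig, \emph{A generalization of Steinberg's cross section}, J. Amer. Math. Soc. \textbf{25} (2012), 739--757.

\bibitem[KS90]{KS90} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

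\bibitem[KNPS15]{KNPS} L. Katzarkov, A. Noll, P. Pandit, and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. \textbf{336} (2015), 853--903.

\bibitem[KL88]{KL88} D. Kazhdan and G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. \textbf{62} (1988), 129--168.

\bibitem[KT22]{KT} O. Kivinen and C.-C. Tsai, \emph{Shalika germs for tamely ramified elements in $GL_n$}, arXiv:2209.02509.

\bibitem[LM20]{LM} Q. Li and T. Mochizuki, \emph{Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces}, preprint, 2020.

\bibitem[Lus80]{Lu80} G. Lusztig, \emph{On the reflection representation of a finite Chevalley group}, Representation theory of Lie groups, London Math. Soc. Lecture Note Ser. 34, 325--337.

\bibitem[MS24]{MS24} D. Maulik and J. Shen, \emph{The $P=W$ conjecture for $GL_n$}, Ann. of Math. \textbf{200} (2024), 529--556.

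\bibitem[MY14]{MY14} D. Maulik and Z. Yun, \emph{Macdonald formula for curves with planar singularities}, J. Reine Angew. Math. \textbf{694} (2014), 27--48.

\bibitem[MiS13]{MiS13} L. Migliorini and V. Shende, \emph{A support theorem for Hilbert schemes of planar curves}, J. Eur. Math. Soc. \textbf{15} (2013), 2353--2367.

\bibitem[Moc16]{Mo16} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016), 1021--1073.

\bibitem[Mul26]{MD26} \emph{Multiplicative decomposition theorem via deformation quantizations}, arXiv:2612.10076.

\bibitem[Ng\^o10]{Ng10} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[ORS18]{ORS} A. Oblomkov, J. Rasmussen, and V. Shende, \emph{The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link}, Geom. Topol. \textbf{22} (2018), 645--691.

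\bibitem[OY16]{OY16} A. Oblomkov and Z. Yun, \emph{Geometric representations of graded and rational Cherednik algebras}, Adv. Math. \textbf{292} (2016), 601--706.

\bibitem[PS86]{PS86} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.

\bibitem[Rob56]{Ro56} A. Robinson, \emph{Complete theories}, North-Holland, 1956.

\bibitem[SY79]{SY79} R. Schoen and S.-T. Yau, \emph{Compact group actions and the topology of manifolds with nonpositive curvature}, Topology \textbf{18} (1979), 361--380.

\bibitem[STZ17]{STZ} V. Shende, D. Treumann, and E. Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. \textbf{207} (2017), 1031--1133.

\bibitem[Sim88]{Si88} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988), 867--918.

\bibitem[Sim90]{Si90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

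\bibitem[Su26]{Su26} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\bibitem[Tri21]{Tr21} M.-T. Q. Trinh, \emph{From the Hecke category to the unipotent locus}, arXiv:2106.07444.

\bibitem[Tsa16]{Ts} C.-C. Tsai, \emph{Components of affine Springer fibers}, arXiv preprint, 2016.

\bibitem[Yun11]{Yu11} Z. Yun, \emph{Global Springer theory}, Adv. Math. \textbf{228} (2011), 266--328.

\bibitem[Yun12]{Yu12} Z. Yun, \emph{Langlands duality and global Springer theory}, Compos. Math. \textbf{148} (2012), 835--867.

\bibitem[Yun26]{Yu26} Z. Yun, \emph{Perverse filtration on the cohomology of affine Springer fibers}, arXiv:2606.01507.

\end{thebibliography}

\end{document}
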